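\documentclass{elsart}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vs}{\vec\sigma}
\newcommand{\dn}{\downarrow}
\begin{document}

\begin{frontmatter}
\title{Nothing but spin waves: the quantum Hall ferromagnet at low temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At filling factor $\nu=1$, electrons in the lowest Landau level form an itinerant ferromagnet. Starting from the projected Coulomb Hamiltonian, we prove that in the thermodynamic limit its free energy is that of an ideal gas of spin waves, up to an error $O(T^{2+\delta})$ with $\delta>0$. The estimate is uniform in the Zeeman energy, which may vanish, and it determines the low-temperature magnetization and entropy. We also give explicit bounds on the magnetization which hold at every temperature. The main tool is an inequality, with sharp constant, between the energy of any translationally invariant state and the misalignment of its spins.
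\end{abstract}
\end{frontmatter}

\section{Introduction}

The order of a cold ferromagnet is degraded by spin waves. These excitations are dilute at low temperatures, and since the work of Bloch \cite{bloch} it has been customary to treat them as free bosons. Justifying this is hard even when the spins are attached to lattice sites, because a large system contains macroscopically many spin waves at any positive temperature. For the Heisenberg model the leading free energy was established by Correggi, Giuliani and Seiringer \cite{cgs} in three dimensions and by Napi\'orkowski and Seiringer \cite{ns} in one. The two-dimensional case was completed only recently by Klippel \cite{klippel}.

In an itinerant ferromagnet the electrons which carry the moment can also move. An especially clean example is a two-dimensional electron system in a strong magnetic field at Landau level filling factor $\nu=1$. Its ground state is fully polarized, its single spin-flip spectrum is known exactly \cite{kh}, and its magnetization has been measured as a function of temperature \cite{expt}. In his survey of the fractional Hall regime, MacDonald \cite{macd} singled out the theory of this temperature dependence as a test case for itinerant magnetism. The obstacle is that collective spin fluctuations and the underlying fermions have to be treated together.

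Existing calculations take one of two routes. Read and Sachdev \cite{rs} replace the electrons by a continuum spin field, an approach later refined by $1/N$ corrections and Monte Carlo studies of the Heisenberg model \cite{timm}. It is then an assumption that the charge degrees of freedom can be dropped, and the Coulomb energy of spin textures has been argued to matter \cite{brey}. Microscopic calculations keep the electrons, but they sum selected diagrams or diagonalize very small systems \cite{km,kpm}. As far as we know, neither route has produced a result with a controlled error in the thermodynamic limit. The theorems for the Heisenberg model cannot simply be borrowed. The Coulomb problem has no small coupling constant, its interaction has long range, and a Landau level has no exponentially localized Wannier basis \cite{rashba}.

Here we solve the low-temperature problem for the electronic Hamiltonian itself. The limiting formula is the one anticipated by spin-wave theory. What is new is its proof, with a power-law error, together with two inequalities which are not restricted to low temperatures.

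Section 2 defines the model and states the results. In Section 3 we show that the spin stiffness controls spin misalignment in every uniform state, however strongly correlated. We use this in Section 4 to bound the free energy from below by that of a system of localized spins, which is estimated in Section 5. Section 6 treats the magnetization at arbitrary temperature and supplies the matching upper bound. Section 7 contains some closing comments.

\section{The $\nu=1$ Ferromagnet in Brief}

We set the magnetic length, the Coulomb energy at that distance, and $k_B$ equal to one. There are $N$ electrons on a square torus of side $L=\sqrt{2\pi N}$, and we take $N$ to be a perfect square. For wavevectors $q\in(2\pi/L)\mathbb Z^2$ the magnetic translations act on the $N$ orbitals of the lowest Landau level and satisfy $\tau_q\tau_k=e^{iq\wedge k/2}\tau_{q+k}$. To an orbital operator $F$ we associate a charge and a spin,
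\begin{equation}
\rho(F)=\sum F_{ij}\,c^\dagger_{is}c_{js}-\Tr F,\qquad
\vs(F)=\sum F_{ij}\,c^\dagger_{is}\vs_{ss'}c_{js'} .
\end{equation}
Up to a constant the Hamiltonian is $H+hN_\dn$. Here $h\ge0$ is the Zeeman splitting, $N_\dn$ counts minority spins, and
\begin{equation}
H=\frac1N\sum_{q\ne0}w(q)\,\rho(\tau_q)^\dagger\rho(\tau_q),\qquad
w(q)=\frac{e^{-q^2/2}}{2|q|}.
\label{eq:H}
\end{equation}
The filled majority spin level has zero energy. A long-wavelength spin wave has energy $h+Jk^2$, where
\begin{equation}
J=4\pi\rho_s=\frac12\int\frac{d^2q}{2\pi}\,q^2w(q)=\frac14\sqrt{\frac\pi2}
\label{eq:J}
\end{equation}
and $\rho_s$ is the spin stiffness.

Let $f$ and $s$ be the free energy and entropy per electron, and let $m=1-2\langle N_\dn\rangle/N$ be the polarization. Statements about these quantities refer to every limit point as $N\to\infty$ at fixed $T=1/\beta$ and $h$. The letters $C$ and $c$ denote positive constants which may change from line to line but do not depend on $T$, $h$, $N$ or the state.

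Our main result is that \textit{there are $\delta>0$ and $T_0>0$ such that, for $T\le T_0$ and all $h\ge0$,}
\begin{equation}
|f-f_0|\le CT^{2+\delta},\qquad
f_0=-\frac{T^2}{2J}\sum_{j\ge1}\frac{e^{-jh/T}}{j^2}.
\label{eq:main}
\end{equation}
\textit{Moreover $|s+\partial_Tf_0|\le CT^{1+\delta/2}$, and for $h\ge T^{1+\delta}$}
\begin{equation}
\Big|\,m-1-\frac TJ\ln(1-e^{-h/T})\Big|\le CT\Big(\frac{T^{1+\delta}}h\Big)^{1/2}.
\label{eq:mag}
\end{equation}
In particular $s\sim\pi T/24\rho_s$ at zero Zeeman energy. Eq.~(\ref{eq:mag}) fixes the leading depolarization at every fixed ratio $h/T>0$, and also in the window $T^{1+\delta}\le h\ll T$, where it is logarithmic. We also show that \textit{for all $T>0$ and $h>0$, $m\ge\tanh(h/4T)$ and}
\begin{equation}
\frac{1-m}{m}\Big(J+\frac T2+0.55\,\frac{1-m}{m}\Big)\ge-T\ln(1-e^{-h/T}).
\label{eq:allT}
\end{equation}

It is convenient to use Zak's representation \cite{zak} of the Landau level. Orbitals are functions with $u(\xi_1+1,\xi_2)=u(\xi)$ and $u(\xi_1,\xi_2+1)=e^{2\pi i\xi_1}u(\xi)$. Inner products are averages over the unit square, and
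\begin{equation}
(\tau_qu)(\xi)=e^{-i\pi\bar q_1(2\xi_2+\bar q_2)}u(\xi+\bar q),\qquad \bar q=q/\sqrt{2\pi}.
\label{eq:zak}
\end{equation}
In the infinite plane $\xi$ is continuous and $\tau_q=e^{iq\cdot R}$, where $R$ is the guiding center. The eigenstates of $R^2$ are the usual circular orbitals $|j\rangle$, $j\ge0$, and $|0\rangle$ is proportional to
\[
\theta(\xi)=\sum_{j\in\mathbb Z}e^{-\pi(\xi_2-j)^2+2\pi ij\xi_1}.
\]
On the torus $\xi$ is restricted to a grid of spacing $N^{-1/2}$. By Poisson summation, a torus matrix element of $\tau_q$ between smooth orbitals is a sum, with signs, of the planar ones over $q+L\mathbb Z^2$.

The $\tau_q$ with $q$ in the period cell $[-L/2,L/2)^2$ form an orthogonal basis of the orbital operators on the torus. Translational invariance of the Gibbs state therefore gives
\begin{equation}
\langle\rho(F)\rangle=0,\qquad
\langle\rho(F)\rho(G)\rangle=\int\Tr(F\tau_q)\Tr(G\tau_q^\dagger)\,d\mu(q).
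\label{eq:mu}
\end{equation}
The structure factor $\mu=\mu_N$ places weight $N^{-2}\langle\rho(\tau_q)^\dagger\rho(\tau_q)\rangle$ at each $q$ in the cell. For normalized orbitals $\|\rho(|u\rangle\langle u'|)\|\le3$. Taking $u$ and $u'$ to be translates of $|0\rangle$ shows that $\mu_N$ gives every unit disc a weight at most $C$.

Along a subsequence, then, $\mu_N$ converges on compact sets and all correlation functions of smooth orbitals converge. The limit is a state of the infinite plane in which Eq.~(\ref{eq:mu}) holds whenever $F$ and $G$ have rapidly decreasing matrix elements in the basis $|j\rangle$. We call any state with this property \textit{uniform}, and represent it by a vector $\psi$. Its energy per electron is defined as $\epsilon=\int w\,d\mu$. Because $w$ is positive, a limit of Gibbs states has $\epsilon\le\liminf\langle H\rangle/N$.

Within a Landau level the charge correlations determine the rotationally invariant spin correlations. This exchange property is a relative of the self-duality of the structure factor \cite{haldane}. With $E_{ij}=\sum_sc^\dagger_{is}c_{js}$ we have
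\[
\sum_{ss'}c^\dagger_{is}c_{js'}c^\dagger_{ks'}c_{ls}=2\delta_{jk}E_{il}+\delta_{kl}E_{ij}-E_{il}E_{kj}.
\]
Completeness of the Pauli matrices and Eq.~(\ref{eq:mu}) then give, on the torus and in the plane,
\begin{align}
W(F,G)&\equiv\Tr F\,\Tr G+2\Tr FG-\langle\vs(F)\cdot\vs(G)\rangle\nonumber\\
&=\int\big[\,2\Tr(F\tau_q^\dagger G\tau_q)+g(q)\big]\,d\mu(q),
\label{eq:W}
\end{align}
where $g(q)=\Tr(F\tau_q)\Tr(G\tau_q^\dagger)$. In the plane
\begin{equation}
\Tr(F\tau_q^\dagger G\tau_q)=\int\frac{d^2k}{2\pi}\,g(k)\,e^{ik\wedge q}.
\label{eq:FT}
\end{equation}
The form $W$ vanishes in the ground state and measures the loss of spin alignment.

\section{Spin Stiffness of an Arbitrary Uniform State}

To average the spin over an area of order $t\ge1/2$ we use
\[
\gamma_t=(1-\lambda)\sum_j\lambda^j|j\rangle\langle j|,\qquad
1-\lambda=\frac1{t+1/2},
\]
for which $\Tr(\gamma_t\tau_k)=e^{-tk^2/2}$. Then $W(\gamma_t,\gamma_{t'})=\Phi(t+t')$, where
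\begin{equation}
\Phi(t)=\int\big[\,2D_t(q)+e^{-tq^2/2}\big]\,d\mu(q),\qquad D_t(q)=\frac{e^{-q^2/2t}}t.
\label{eq:Phi}
\end{equation}
In this section we prove that \textit{in every uniform state and for all $t\ge1$}
\begin{equation}
\Phi(t)\le\frac{2t}J\,(1+Ct^{-c})\,\epsilon .
\label{eq:stiff}
\end{equation}
The coefficient $2/J$ cannot be reduced. A spin spiral of wavevector $k$ has $d\mu\propto\sin^2(q\wedge k/2)\,d^2q$, and it attains this value when $k\to0$ and then $t\to\infty$.

The physical idea is that a gradient of the coarse-grained spin forces the local charge to fluctuate, and that $H$ penalizes these fluctuations. We first establish that the spins are aligned locally. We then detect the fluctuations with a commutator.

\textit{Local alignment.} Let $\phi_r=\tau_r|0\rangle$ and $z(r)=\|\rho(|\phi_0\rangle\langle\phi_r|)\psi\|$. By Eq.~(\ref{eq:mu}),
\[
z(r)^2=\int e^{-|q+r|^2/2}\,d\mu(q),
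\]
and translating both orbitals does not change this norm. Now $[\rho(F),\rho(G)]=\rho([F,G])$, and
\[
\big[\,|\phi_0\rangle\langle\phi_r|,\,|\phi_r\rangle\langle\phi_{2r}|\,\big]
=|\phi_0\rangle\langle\phi_{2r}|-\langle\phi_{2r}|\phi_0\rangle\,|\phi_r\rangle\langle\phi_r| .
\]
Hence $z(2r)\le6z(r)+z(0)$. Iteration gives $z(r)\le C(1+|r|)^3z_*$, where $z_*=\sup_{|r|\le1}z(r)\le3$. A unit disc centered at $r$ thus has weight at most $C(1+|r|)^6z_*^2$.

We insert this bound in the tail of the integral for $z_*^2$. For a sufficiently large constant $Q$ the result is $z_*^2\le\mu(|q|\le Q)+z_*^2/2$. Since $w\ge c$ on $|q|\le Q$, we have $z_*^2\le C\epsilon$, and so
\begin{equation}
\mu(|q-r|\le1)\le C\min\{1,(1+|r|)^6\epsilon\}.
\label{eq:crude}
\end{equation}

For $i,j\le n$, repeated commutation with $R$ gives $|\langle i|\tau_q|j\rangle|\le Cn^C(1+|q|)^{-5}$. The $q$-derivatives of these matrix elements of any fixed order are bounded by $Cn^C$. If $F$ and $G$ have norm at most one and are supported on the first $n+1$ orbitals, it follows that
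\begin{equation}
\|\rho(F)\psi\|^2+|W(F,G)|\le Cn^C\epsilon .
\label{eq:local}
\end{equation}
Let $P$ be the projector on the first $n$ orbitals. Let $\Pi$ project on the many-electron states in which these orbitals carry their maximal spin $n/2$. Since $1-\Pi\le n(n+2)-\vs(P)^2$,
\begin{equation}
\langle1-\Pi\rangle\le W(P,P)\le Cn^C\epsilon .
\label{eq:Pi}
\end{equation}

\textit{A local charge.} For large $n$ there is a real diagonal matrix $A$ with bounded entries, supported on the first $n-1$ orbitals, such that
\begin{equation}
\|\rho(A)\psi\|^2\le(1+Cn^{-c})\epsilon,\qquad
\kappa\equiv\frac12\int\frac{d^2q}{2\pi}\,q^2|\Tr A\tau_q|^2=J+O(n^{-c}).
\label{eq:A}
\end{equation}
To construct it, first take $\Tr A\tau_q$ to be $\sqrt{w(q)}$ times a smooth radial cutoff. The cutoff rises from zero near the origin to one at $|q|=\eta$. This gives $\|\rho(A)\psi\|^2\le\epsilon$ and $\kappa=J+O(\eta^3)$, and $A$ is diagonal by rotational symmetry.

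The functions $\langle j|\tau_q|j\rangle$ are orthonormal eigenfunctions of $-\nabla_q^2+q^2/4$ with eigenvalues $2j+1$. Therefore $|A_{jj}|\le C_l\,\eta^{-C_l}(2j+1)^{-l}$ for every $l$. Fix $l$ large and discard the entries with $j\ge n-1$. This changes $\sqrt\kappa$ by at most $C\eta^{-C}/n$. By Eq.~(\ref{eq:local}) it changes $\|\rho(A)\psi\|$ by at most $C\eta^{-C}\sqrt\epsilon/n$. Taking $\eta$ to be a small negative power of $n$ gives Eq.~(\ref{eq:A}).

\textit{The commutator.} For $\alpha=1,2$ define $Y_\alpha=i[R_\alpha,A]$ and $Z_\alpha=i[A,Y_\alpha]$. These Hermitian matrices are supported in $P$, traceless, and odd under inversion. They obey $\Tr Z_\alpha R_{\alpha'}=\Tr Y_\alpha Y_{\alpha'}=\kappa\delta_{\alpha\alpha'}$, so that
\begin{equation}
\Tr Z_\alpha\tau_k=i\kappa k_\alpha+O(n^C|k|^3).
\label{eq:Z}
\end{equation}

For $t\ge1$ let $G_\alpha$ be the gradient of $\gamma_t$, defined by $\Tr G_\alpha\tau_k=ik_\alpha e^{-tk^2/2}$. It is the commutator of $i\gamma_t$ with a component of $\pm R$. Its only nonzero entries join $j$ and $j+1$, and they have modulus $\sqrt{(j+1)/2}\,(1-\lambda)^2\lambda^j$. Put $\tilde G_\alpha=(1-P)G_\alpha(1-P)$. From the explicit entries we read off three facts:
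\begin{itemize}
\item $\tilde G_\alpha$ is traceless and has trace norm at most $Ct^{-1/2}$.
\item $G_\alpha-\tilde G_\alpha$ is supported on the first $n+1$ orbitals and has norm at most $C\sqrt n\,t^{-2}$.
\item $\tilde G_\alpha^2\le Ct^{-2}(1-P)\gamma_t$, because $(j+1)(1-\lambda)\lambda^j\le1$.
\end{itemize}
The operators $\vec B_\alpha=\vs(\tilde G_\alpha)$ have norm at most $Ct^{-1/2}$. They commute with $\Pi$ and with all charges and spins supported in $P$. Set
\[
X=\sum_\alpha\vec B_\alpha\cdot\vs(Y_\alpha),\qquad
X'=i[\rho(A),X]=\sum_\alpha\vec B_\alpha\cdot\vs(Z_\alpha).
\]

A unitary transformation of the first $n$ orbitals acts on the range of $\Pi$ as multiplication by its determinant. Thus $\rho(A)\Pi=0$, so $\Pi X'=-i\Pi X\rho(A)$ and $\Pi X'\Pi=0$. Consequently
\[
\langle X'\rangle=2\,{\rm Re}\,\langle\Pi X'\rangle+\langle(1-\Pi)X'(1-\Pi)\rangle .
\]
On the other hand $\langle X'\rangle=-\sum_\alpha W(Z_\alpha,\tilde G_\alpha)$. With Eq.~(\ref{eq:Pi}) we obtain
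\begin{equation}
-\sum_\alpha W(Z_\alpha,\tilde G_\alpha)\le2\,\|X\Pi\psi\|\,\|\rho(A)\psi\|+Cn^Ct^{-1/2}\epsilon .
\label{eq:CS}
\end{equation}

The same invariance determines $\Pi X^2\Pi$. For traceless $Y$ and $Y'$ supported in $P$, the expression $\Pi\sigma^a(Y)\sigma^b(Y')\Pi$ is an $SU(n)$-invariant bilinear form. It is therefore proportional to $\Tr YY'$. Evaluating it at $Y=Y'=|0\rangle\langle0|-|1\rangle\langle1|$, and using the permutation symmetry of the $n$ spins, gives
\[
\Pi\sigma^a(Y)\sigma^b(Y')\Pi=\frac{n\Tr YY'}{n-1}\,
\Pi\Big[\sigma_0^a\sigma_0^b-\frac{\sigma^a(P)\sigma^b(P)}{n^2}\Big]\Pi ,
\]
where $\vs_0=\vs(|0\rangle\langle0|)$. The second term contributes a negative square to $\Pi X^2\Pi$. Dropping it and using Eq.~(\ref{eq:Pi}) again,
\begin{align}
\|X\Pi\psi\|^2&\le\frac{n\kappa}{n-1}\sum_\alpha\|\vs_0\cdot\vec B_\alpha\,\Pi\psi\|^2\nonumber\\
&\le\frac{n+1}{n-1}\,\kappa\sum_\alpha\langle(\vs_0\cdot\vec B_\alpha)^2\rangle+Cn^Ct^{-1}\epsilon .
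\label{eq:X}
\end{align}
The Pauli algebra gives $(\vs_0\cdot\vec B_\alpha)^2\le\vec B_\alpha^2-2\vs_0\cdot\vs(\tilde G_\alpha^2)$. The ground state values of the two terms on the right cancel exactly, leaving
\begin{equation}
\langle(\vs_0\cdot\vec B_\alpha)^2\rangle\le-W(\tilde G_\alpha,\tilde G_\alpha)+2W(|0\rangle\langle0|,\tilde G_\alpha^2).
\label{eq:zp}
\end{equation}
This cancellation is the reason why zero-point spin fluctuations do not appear in Eq.~(\ref{eq:stiff}).

\textit{Error terms.} Let $\Theta(t)=\sup_{t'\ge t}\Phi(t')/t'$, which is finite by Eq.~(\ref{eq:crude}). We write $\mathcal E$ for any quantity bounded by $Cn^Ct^{-1/2}(\Theta(t)+\epsilon)$.

The quantity $W(|0\rangle\langle0|,|u\rangle\langle u|)$ is nonnegative when $u$ is orthogonal or equal to $|0\rangle$. The last term in Eq.~(\ref{eq:zp}) is therefore at most $Ct^{-2}\Phi(t+1/2)$, which is of the form $\mathcal E$.

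To estimate the other terms, suppose that $g(k)=v(k)k_\alpha e^{-tk^2/2}$. Assume that the derivatives of $v$ of order $j\le6$ are bounded by $v_0t^{j/2}(1+tk^2)^{3/2}$. Rescaling $k$ and integrating by parts bounds Eq.~(\ref{eq:FT}) by $Cv_0t^{-3/2}(1+q^2/t)^{-3}$, while $|g(q)|\le Cv_0e^{-q^2/4}$. Eq.~(\ref{eq:Phi}) implies
\begin{equation}
\mu(|q|\le r)\le C\,\Theta(t)\,r^4\qquad(r^2\ge t).
\label{eq:ball}
\end{equation}
Such a $g$ therefore contributes at most $Cv_0t^{1/2}(\Theta(t)+\epsilon)$ to Eq.~(\ref{eq:W}).

We apply this with $v_0=Cn^Ct^{-3/2}$, both to the remainder in Eq.~(\ref{eq:Z}) and to $v(k)=\Tr[(G_\alpha-\tilde G_\alpha)\tau_{\pm k}]$. Terms in which both arguments of $W$ are supported on the first $n+1$ orbitals contain a factor $G_\alpha-\tilde G_\alpha$ and are covered by Eq.~(\ref{eq:local}). In the main terms, multiplication of $g$ by $k^2$ amounts to applying $-2\partial_t$ to $\Phi$. Thus
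\[
-\sum_\alpha W(Z_\alpha,\tilde G_\alpha)=2\kappa\Phi'(t)+\mathcal E,\qquad
-\sum_\alpha W(\tilde G_\alpha,\tilde G_\alpha)=2\Phi'(2t)+\mathcal E .
\]

We now combine Eqs.~(\ref{eq:A}) and (\ref{eq:CS})--(\ref{eq:zp}). In Eq.~(\ref{eq:CS}) we use $2xy\le\chi x^2+y^2/\chi$ with $\chi=(n-1)/(2n+2)$. The result, for all large $n$ and all $t\ge1$, is
\begin{equation}
2\Phi'(t)-\Phi'(2t)\le\frac{2\epsilon}J(1+Cn^{-c})+Cn^Ct^{-1/2}\big(\Theta(t)+\epsilon\big).
\label{eq:rec}
\end{equation}

Let $\Lambda(t)=\sup_{t'\ge t}\Phi'(t')$. It is finite by Eq.~(\ref{eq:crude}), and nonnegative because $\Phi\ge0$. Taking suprema shows that $\Lambda(t)$ is bounded by the right side of Eq.~(\ref{eq:rec}). Also $\Theta(t)\le\Phi(t)/t+\Lambda(t)$.

First fix $n$, and fix $t_0$ so large that $Cn^Ct_0^{-1/2}\le1/2$. Eq.~(\ref{eq:crude}) gives $\Phi\le C\epsilon$ on $[1,t_0]$. Hence $\Lambda(t_0)\le C\epsilon$ and $\Theta(1)\le C\epsilon$. With this known, let $n$ be a small positive power of $t$. Then $\Lambda(t)\le(2\epsilon/J)(1+Ct^{-c})$ for large $t$, and integration proves Eq.~(\ref{eq:stiff}).

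\section{From Itinerant Electrons to Localized Spins}

Eq.~(\ref{eq:stiff}) says that the Coulomb energy is at least the energy of a Heisenberg coupling which has range $\sqrt t$ and nearly the same stiffness. To compare entropies as well we need a lattice of orbitals. We use magnetic Wannier functions of the kind constructed by Rashba, Zhukov and Efros \cite{rashba}. Their slow decay will cost only a logarithm.

On the torus let $u=\theta/|\theta|$, with $u=1$ at the zero of $\theta$ in the unit square. For the $N$ sites $x\in\sqrt{2\pi}\,\mathbb Z^2$ modulo $L$, Eq.~(\ref{eq:zak}) shows that the $\tau_x$ multiply $u$ by distinct plane waves in $\xi$. The orbitals $\tau_xu$ therefore form an orthonormal basis. We denote their projectors by $P_x$. With distances taken modulo $L$, the overlap $U(q)=|\langle u|\tau_q|u\rangle|^2$ satisfies
\begin{equation}
\sum_xU(q-x)=1,\qquad U(q)\le C(1+|q|)^{-4}.
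\label{eq:U}
\end{equation}

The first relation is completeness. For the second, write $q=x+q'$ with $q'$ bounded. Up to a phase, $\langle u|\tau_q|u\rangle$ is a Fourier coefficient, with index of order $|x|$, of the periodic function $\bar u\,\tau_{q'}u$. Now $\theta$ is a Gaussian times a Jacobi theta function and has one simple zero per cell. The periodic function thus has modulus one and third derivatives bounded by $C/d^3$, where $d$ is the distance to the nearer of two singular points.

Take its third finite difference along an axis. The step $\eta\le C/|x|$ can be chosen on the grid so that it advances the Fourier phase by an angle between $\pi/2$ and $\pi$. This does not reduce the modulus of the coefficient. The difference is bounded by $C\min(1,\eta^3/d^3)$, whose grid average is at most $C\eta^2$. Eq.~(\ref{eq:U}) follows.

Consider now a convergent subsequence of Gibbs states, and omit terms which vanish as $N\to\infty$. Since $f\le0$ we have $\epsilon\le T\ln4$. Eqs.~(\ref{eq:crude}) and (\ref{eq:ball}) give $\mu(|q|\le r)\le C\min(\epsilon r^4,r^2)$ for $r\ge1$. A sum over dyadic shells then yields
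\begin{equation}
\int\frac{d\mu(q)}{(1+q^2/t)^2}\le Ct^2\bar\epsilon,\qquad
\bar\epsilon=\epsilon\ln(2+1/\epsilon),\quad t\ge1.
\label{eq:log}
\end{equation}
The probability that a Wannier orbital is empty or doubly occupied is therefore
\begin{equation}
p=\langle\rho(P_x)^2\rangle=\int U\,d\mu_N\le C\bar\epsilon .
\label{eq:p}
\end{equation}

For the spins $\vs_x=\vs(P_x)$ on distinct sites, Eq.~(\ref{eq:W}) gives
\[
1-\langle\vs_x\cdot\vs_y\rangle\le2\int U(q+x-y)\,d\mu_N(q)+p .
\]
We sum this over $y$ with weight $D_t(x-y)$, using
\[
\sum_yD_t(y)U(q-y)\le D_t(q)+Ct^{-3/2}(1+q^2/t)^{-2}.
\]
To check the last inequality, note that for $|q-y|\le|q|/2+\sqrt t$ we have $|D_t(y)-D_t(q)|\le Ct^{-3/2}e^{-cq^2/t}|q-y|$, and that $\sum_y|q-y|U(q-y)\le C$. For the remaining $y$ we use $U\le C(|q|+\sqrt t)^{-4}$ and $\sum_yD_t(y)\le C$.

Define the Heisenberg Hamiltonian, as a sum over ordered pairs,
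\begin{equation}
H_t=\frac J{2t}\sum_{x\ne y}D_t(x-y)\,(1-\vs_x\cdot\vs_y).
\label{eq:Ht}
\end{equation}
Eqs.~(\ref{eq:stiff}) and (\ref{eq:log}) now show that
\begin{equation}
\langle H_t\rangle/N\le(1+Ct^{-c})\epsilon+Ct^{-1/2}\bar\epsilon .
\label{eq:compare}
\end{equation}

It remains to remove the charges. We map the four states of each orbital isometrically into the product of a spin $1/2$ and a three-valued label which records the occupation. Empty and doubly occupied orbitals are assigned spin up. Tracing out the labels gives a state of $N$ localized spins.

This operation does not increase $N_\dn$. It changes each $\langle\vs_x\cdot\vs_y\rangle$ by at most $3p$, so Eq.~(\ref{eq:compare}) remains true. By subadditivity it lowers the entropy by at most $Np\ln(2e/p)$.

Choose $t=T^{-0.98}$. Since $\bar\epsilon\le C(\epsilon\ln\beta+T^{10})$, the lost entropy costs at most $CT\epsilon\ln^2\beta+CT^9$ in free energy per site. This cost and the errors in Eq.~(\ref{eq:compare}) are absorbed, up to $CT^3$, by giving up a fraction $T^c$ of the energy. For small $T$ the Gibbs variational principle gives
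\begin{equation}
f\ge-\frac TN\ln\Tr_{\rm spins}e^{-\beta[(1-T^c)H_t+hN_\dn]}-CT^3 .
\label{eq:reduce}
\end{equation}

\section{Counting Spin Waves}

We need the free energy of $H_t$ with a range that grows as $T\to0$, uniformly in $h$, and so we estimate it directly. The division into boxes and the bound on the energy in terms of the total spin follow the strategy of Ref.~\cite{cgs}. The long range simplifies matters, because it locks many spins into one large spin.

Put $\zeta=T^{-1/100}$, so that $t=\beta/\zeta^2$. Group the sites into square cells of $M\simeq\beta/\zeta^3$ sites, and the cells into boxes of $K\times K$ cells with $K\simeq\zeta^4$. A box has $N_b=MK^2\simeq\beta\zeta^5$ sites. Every term of $H_t$ is nonnegative, so dropping couplings increases the partition function. We keep only couplings inside boxes. The $o(N)$ sites left over do not affect the limit. Call the Hamiltonian of one box $H_b$ and its factor in the partition function $Z_b$. Below, $\vartheta$ stands for various factors $1-O(T^c)$.

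For any $M$ spins with total spin $M/2-j$,
\begin{equation}
\sum_{x\ne y}(1-\vs_x\cdot\vs_y)=4j(M+1-j)\ge2Mj .
\label{eq:cas}
\end{equation}
The couplings within a cell, or between adjacent cells, are at least $c/t^2$. If cell $i$ has spin $M/2-j_i$, its internal energy is therefore at least $cMj_i/t^2\simeq c\zeta Tj_i$. There are at most $M^{j_i}$ such multiplets, and
\begin{equation}
\sum_{j\ge0}M^je^{-c\zeta j}\le1+e^{-c\zeta/2}.
\label{eq:mult}
\end{equation}

Next we generate a small Zeeman field from the exchange energy. In any state, $d(x,y)=\langle1-\vs_x\cdot\vs_y\rangle^{1/2}$, with $d(x,x)=0$, obeys the triangle inequality. The reason is that, in the doublet sector of three spins, the three singlet projectors project on unit vectors which add to zero. The root mean square of $d$ over two cells then obeys the triangle inequality as well.

Any two cells are joined by at most $2K$ steps between adjacent cells. The mean of $d^2$ over the box is thus at most $CKt^2M^{-2}\langle H_b\rangle$. Applying Eq.~(\ref{eq:cas}) to the whole box, with total spin $S$, gives
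\[
N_b/2-S\le CK^3t^2M^{-1}H_b\le C\zeta^{11}\beta H_b .
\]
A multiplet has at most $N_b+1$ members, and its smallest value of $N_\dn$ is $N_b/2-S$. Giving up a fraction $1/\zeta$ of $H_b$, we obtain
\begin{equation}
Z_b\le(N_b+1)\Tr e^{-\beta[\vartheta H_b+(h+2h_0)N_\dn]},\qquad h_0=T\zeta^{-13}.
\label{eq:h0}
\end{equation}
By Eq.~(\ref{eq:mult}), states with $N_\dn>\zeta^{22}$ contribute at most $e^{-2\zeta^9}(2M+2)^{K^2}\le1$ to this trace. We may confine attention to $N_\dn\le\zeta^{22}$.

Drop the couplings between cells whose centers $r_i$ and $r_l$ are more than $\sqrt t\ln\beta$ apart. For the other pairs of cells, $D_t(x-y)\ge\vartheta D_t(r_i-r_l)$. The cell spins obey $\vec S_i^{\,2}\le\frac M2(\frac M2+1)$, and expanding $(\vec S_i-\vec S_l)^2$ gives
\begin{align*}
\sum_{x\in i,\,y\in l}(1-\vs_x\cdot\vs_y)&=M^2-4\vec S_i\cdot\vec S_l\\
&\ge2(S_i^--S_l^-)(S_i^+-S_l^+)-2(N_{\dn i}+N_{\dn l}).
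\end{align*}

Fix a multiplet in each cell and introduce Holstein--Primakoff bosons $a_i$ \cite{hp}. Then $N_{\dn i}=j_i+a_i^\dagger a_i$, and $S_i^+/\sqrt M=a_i+O(\zeta^{33}/M)$ on the states retained. Replace $S_i^+$ by $\sqrt M a_i$ and omit the terms in $N_{\dn i}$ in the last inequality. This changes the energy by at most $CK^2\zeta^{44}/(tM)\le C\zeta^{57}T^2\le T$. The coupling between cells becomes $\vartheta$ times
\[
\sum_{il}\Omega_{il}\,a_i^\dagger a_l=\frac Jt{\sum_{il}}'MD_t(r_i-r_l)\,(a_i-a_l)^\dagger(a_i-a_l),
\]
where the prime indicates the pairs kept. By the min-max principle we may extend the trace to all boson states. The sum over multiplets gives a factor at most 2, by Eq.~(\ref{eq:mult}). Hence
\begin{equation}
\ln Z_b\le C\ln\beta-\Tr\ln\big(1-e^{-\beta(\vartheta\Omega+h+2h_0)}\big).
\label{eq:bose}
\end{equation}

Closing the box periodically changes $\Omega$ by a matrix of rank at most $CK\sqrt{t/M}\ln\beta$. The contribution of an eigenvalue to Eq.~(\ref{eq:bose}) is monotone and at most $C\ln\beta$. By interlacing, the trace changes by at most $C\zeta^{9/2}\ln^2\beta$. Poisson summation gives the periodic eigenvalues,
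\[
\Omega_k=\frac{2J}t\big(1-e^{-tk^2/2}\big)+O(T^{10}),
\]
for $k$ in the Brillouin zone of the lattice of cells.

Modes with $k^2>\zeta T$ have $\beta\Omega_k\ge c\zeta$ and are negligible. The others have $\Omega_k+h_0\ge\vartheta Jk^2$. The resulting summand decreases with $|k|$, so its sum over points off the coordinate axes is at most its integral with measure $N_b\,d^2k/2\pi$. The axes contribute at most $CK\ln\beta$. Since $f_0=T\int(d^2k/2\pi)\ln(1-e^{-\beta(Jk^2+h)})$, we arrive at
\[
\ln Z_b\le-\beta N_bf_0/\vartheta+C\zeta^{9/2}\ln^2\beta .
\]
Finally $N_b\simeq\beta\zeta^5$ and $|f_0|\le CT^2$, so Eq.~(\ref{eq:reduce}) gives
\begin{equation}
f\ge f_0-CT^{2+\delta}
\label{eq:lower}
\end{equation}
for some $\delta\in(0,1/2)$ and all $h\ge0$.

\section{Magnetization at Arbitrary Temperature}

We have shown that the electrons have no more low-energy states than spin-wave theory allows. We now show that the spin waves really are excited. The arguments apply at any temperature. We work on the torus with $h>0$.

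The bound $m\ge\tanh(h/4T)$ says that interactions never reduce the polarization below its free-electron value. A bound of this kind was found for a Hubbard model by Aizenman and Lieb \cite{al}. Here it follows from the positivity which underlies sign-free Monte Carlo methods for Landau levels \cite{imaz}.

The Hamiltonian $H$ is a sum of squares of operators $\rho(F)$ with $F$ Hermitian. By the Trotter formula and Gaussian integration, $e^{-\beta H}$ is a limit of averages of products of factors $e^{i\rho(F)}$. The projector on $N$ electrons is an average of the same type. Let such a product correspond to an orbital unitary $V$ with eigenvalues $e^{i\varphi_j}$. Its Fock space trace against $e^{\beta h(N_\uparrow-N_\dn)/2}$ is
\[
\frac{\det(1+e^{\beta h/2}V)\det(1+e^{-\beta h/2}V)}{\det V}
=\prod_j\big[2\cosh(\beta h/2)+2\cos\varphi_j\big].
\]
Each factor is positive, and its logarithmic derivative with respect to $\beta h/2$ is at least $\tanh(\beta h/4)$. The averaging measure does not depend on $h$, so the bound follows.

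For Eq.~(\ref{eq:allT}) we adapt Roepstorff's strengthening of the Bogoliubov inequality \cite{roep}. Define
\[
b_k^\dagger=N^{-1/2}\sum(\tau_k)_{ij}\,c^\dagger_{i\dn}c_{j\uparrow},\qquad n_k=\langle b_k^\dagger b_k\rangle,
\]
so that $\langle[b_k,b_k^\dagger]\rangle=m$. Write $\mathcal H=H+hN_\dn$. For any operator $O$, Jensen's inequality in the spectral representation gives
\[
\beta\langle O^\dagger[\mathcal H,O]\rangle\ge\langle O^\dagger O\rangle\ln\frac{\langle O^\dagger O\rangle}{\langle OO^\dagger\rangle}.
\]
Adding the cases $O=b_k$ and $O=b_k^\dagger$, we find
\begin{equation}
n_k\ge\frac m{e^{\beta d_k/m}-1},\qquad d_k=\langle[b_k,[\mathcal H,b_k^\dagger]]\rangle .
\label{eq:roep}
\end{equation}

With $\varphi=q\wedge k/2$, the commutators we need are
\begin{align*}
[\rho(\tau_q),b_k^\dagger]&=2i\sin\varphi\;b^\dagger_{k+q},\\
N[b_k,b_{k+q}^\dagger]&=\cos\varphi\;\sigma^z(\tau_q)+i\sin\varphi\,\big(\rho(\tau_q)+\Tr\tau_q\big).
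\end{align*}
The contribution to $d_k$ which contains $\sigma^z$ is odd in $q$, by inversion symmetry, and drops out. What remains is
\begin{equation}
d_k=hm+\frac4N\sum_{q\ne0}w(q)\sin^2\!\varphi\,
\Big[m+2n_{k+q}-\frac{\langle\rho(\tau_q)^\dagger\rho(\tau_q)\rangle}N\Big].
\label{eq:dk}
\end{equation}
The last term in the bracket can be dropped in an upper bound. As $N\to\infty$ the first contributes at most $mJk^2$.

The middle term is controlled by the exclusion principle. For normalized orbitals $u$ and $u'$, translational invariance shows that $N^{-1}\sum_k|\langle u'|\tau_k|u\rangle|^2n_k$, summed over a period cell, is the probability that $u'\!\dn$ is occupied and $u\!\uparrow$ is empty. This is at most $(1-m)/2$. Choosing Gaussian orbitals gives, for any $r$ and up to terms which vanish as $N\to\infty$,
\begin{equation}
\frac1N\sum_ke^{-|k-r|^2/2}\,n_k\le\frac{1-m}2 .
\label{eq:pauli}
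\end{equation}
Let $\hat e$ be a unit vector perpendicular to $k$. Since $|x|\le\frac23\cosh x$ for real $x$,
\[
8w(q)\sin^2\!\varphi\le k^2\,|q\cdot\hat e|\,e^{-q^2/2}\le\frac{e^{1/2}}3\,k^2\sum_\pm e^{-|q\pm\hat e|^2/2}.
\]
As $e^{1/2}/3<0.55$, Eqs.~(\ref{eq:dk}) and (\ref{eq:pauli}) give $d_k/m\le h+J_mk^2$ with $J_m=J+0.55(1-m)/m$.

Now insert Eq.~(\ref{eq:roep}) in Eq.~(\ref{eq:pauli}) with $r=0$:
\begin{align*}
\frac{1-m}{2m}&\ge\int\frac{d^2k}{2\pi}\,\frac{e^{-k^2/2}}{e^{\beta(h+J_mk^2)}-1}\\
&=\sum_{j\ge1}\frac{e^{-j\beta h}}{1+2j\beta J_m}
\ge\frac{-\ln(1-e^{-\beta h})}{1+2\beta J_m}.
\end{align*}
This is Eq.~(\ref{eq:allT}). At fixed $T$ it forces $m$ to vanish at least as fast as $|\ln h|^{-1/2}$ when $h\to0$, which is a quantitative Mermin--Wagner theorem for the projected Coulomb problem.

We can now complete the proof of Eq.~(\ref{eq:main}). For small $T$ and $h\ge T^3$,
\[
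\frac{1-m}2\ge(1-C\sqrt T)\,\partial_hf_0,\qquad
\partial_hf_0=-\frac T{2J}\ln(1-e^{-h/T}).
\]
If $(1-m)/m\le\sqrt T$ this follows from Eq.~(\ref{eq:allT}). Otherwise it holds because $\partial_hf_0\le CT\ln\beta$. At finite $N$ we have $f(h)=-\frac12\int_h^\infty(1-m)\,dh'$. Fatou's lemma therefore gives $f\le f_0+CT^{5/2}$ for all $h\ge0$. Together with Eq.~(\ref{eq:lower}) this proves Eq.~(\ref{eq:main}).

The statements about $m$ and $s$ follow from concavity of the finite-volume free energy, which places each derivative between the forward and backward difference quotients. For the magnetization we use the step $\frac12(hT^{1+\delta})^{1/2}\le h/2$ and the bound $|\partial_h^2f_0|\le T/(2Jh)$, and obtain Eq.~(\ref{eq:mag}). For the entropy we use the step $T^{1+\delta/2}$ and the bound $|\partial_T^2f_0|\le C$.

\section{Concluding Remarks}

To leading order at low temperatures, the $\nu=1$ electron system is an ideal gas of spin waves with the ground state stiffness. Screening, spin-wave interactions, Skyrmions and the Coulomb energy of spin textures are all contained in Eq.~(\ref{eq:H}). Their combined effect on the free energy is smaller than the leading term by a power of $T$. The proof also shows why itinerancy is unimportant here. Since $\epsilon\le Ts\le CT^2$, Eq.~(\ref{eq:p}) says that only a fraction $O(T^2\ln\beta)$ of the Wannier orbitals are charged. At fixed $h/T$ the fraction of reversed spins is of order $T$.

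The precise form of the interaction played little role. We used that $w$ is radial, bounded below on bounded sets and at most $C/|q|$. We also used that $\sqrt w$ and its derivatives decrease rapidly at infinity and have at most power singularities at the origin. For any other interaction with these properties the results hold with $J$ given by the integral in Eq.~(\ref{eq:J}) and with $0.55$ replaced by another constant.

We have not optimized $\delta$ or $T_0$, and Eq.~(\ref{eq:main}) should be read as an asymptotic statement. For $T$ of order $\rho_s$ we have only the bounds of Section 6. Filling factors away from $\nu=1$, where Skyrmions are already present in the ground state, are not covered.

\begin{thebibliography}{99}
\bibitem{bloch} F. Bloch, Z. Phys. \textbf{61}, 206 (1930).
\bibitem{cgs} M. Correggi, A. Giuliani and R. Seiringer, Commun. Math. Phys. \textbf{339}, 279 (2015).
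\bibitem{ns} M. Napi\'orkowski and R. Seiringer, Lett. Math. Phys. \textbf{111}, 31 (2021).
\bibitem{klippel} A. Klippel, arXiv:2608.25506 and arXiv:2610.10736.
\bibitem{kh} Yu.A. Bychkov, S.V. Iordanskii and G.M. Eliashberg, JETP Lett. \textbf{33}, 143 (1981); C. Kallin and B.I. Halperin, Phys. Rev. B \textbf{30}, 5655 (1984).
\bibitem{expt} S.E. Barrett \textit{et al.}, Phys. Rev. Lett. \textbf{74}, 5112 (1995); M.J. Manfra \textit{et al.}, Phys. Rev. B \textbf{54}, R17327 (1996).
\bibitem{macd} A.H. MacDonald, \textit{No end of tricks: electrons in the fractional quantum Hall regime}, arXiv:cond-mat/9609283.
\bibitem{rs} N. Read and S. Sachdev, Phys. Rev. Lett. \textbf{75}, 3509 (1995).
\bibitem{timm} C. Timm \textit{et al.}, arXiv:cond-mat/9801203; P. Henelius \textit{et al.}, arXiv:cond-mat/9903148.
\bibitem{brey} L. Brey, arXiv:cond-mat/9907007.
\bibitem{km} M. Kasner and A.H. MacDonald, arXiv:cond-mat/9510021.
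\bibitem{kpm} M. Kasner, J.J. Palacios and A.H. MacDonald, arXiv:cond-mat/9808186.
\bibitem{rashba} E.I. Rashba, L.E. Zhukov and A.L. Efros, arXiv:cond-mat/9603037; the obstruction to faster decay is due to D.J. Thouless, J. Phys. C \textbf{17}, L325 (1984).
\bibitem{zak} J. Zak, Phys. Rev. Lett. \textbf{19}, 1385 (1967).
\bibitem{haldane} F.D.M. Haldane, arXiv:1112.0990.
\bibitem{hp} T. Holstein and H. Primakoff, Phys. Rev. \textbf{58}, 1098 (1940).
\bibitem{al} M. Aizenman and E.H. Lieb, Phys. Rev. Lett. \textbf{65}, 1470 (1990).
\bibitem{imaz} M. Ippoliti, R.S.K. Mong, F.F. Assaad and M.P. Zaletel, Phys. Rev. B \textbf{98}, 235108 (2018).
\bibitem{roep} G. Roepstorff, Commun. Math. Phys. \textbf{53}, 143 (1977).
\end{thebibliography}
\end{document}
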